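\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[cm]{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\stars}{\medskip\[\ast\ \ast\ \ast\]}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{remark}\newtheorem{rmk}[thr]{Remark}

\title{The $p$-adic monodromy of hypersurfaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the universal family of hypersurfaces of any degree and any positive dimension in characteristic $p$, we determine the monodromy group of the middle $p$-adic \'etale cohomology. It is the full general linear group over $\Z_p$, unless $p=2$ and the degree and dimension have the same parity, in which case it is the stabilizer of a linear form modulo $2$.
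\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective hypersurface of dimension $n\geq 1$ and degree $d$. The fundamental group of the space of all such hypersurfaces acts on $H^n(X,\Z)$, and its image is known \cite{Be86}. If $n$ is odd, for instance, the image is the whole symplectic group when $d$ is even, and the subgroup preserving a quadratic form modulo $2$ when $d$ is odd. The proof rests on the Picard--Lefschetz formula. So does the $\ell$-adic theory in characteristic $p\neq\ell$ (\cite{De80} 4.4).

\bigskip

Our subject is the case $\ell=p$. Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ now be the geometric generic hypersurface of degree $d$ in $\PP^{n+1}_k$. The \'etale cohomology $H^n(X,\Z_p)$ vanishes for $d\leq n+1$. For $d\geq n+2$ the Hasse--Witt matrix of $X$ is invertible \cite{Ko75}, and $H^n(X,\Z_p)$ is free of rank $h=\binom{d-1}{n+1}$. This is the lattice attached to the unit-root $F$-crystal of the family. The Galois group of the function field of the parameter space acts on it through a closed subgroup $G$ of $\GL_h(\Z_p)$.

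For plane cubics, Igusa's theorem \cite{Ig68} says that $G=\Z_p^\times$. We prove that for all $p$, all $n\geq1$ and all $d\geq n+2$,
\begin{equation}\label{main}
G=\begin{cases}
\text{the stabilizer in $\GL_h(\Z_2)$ of a nonzero linear form mod $2$} & \text{if $p=2$ and $d-n$ is even},\\
\GL_h(\Z_p) & \text{otherwise}.
\end{cases}
\end{equation}
The same statement holds for the sections of a sufficiently large power $L$ of an ample line bundle on a smooth projective toric variety $Y$. There the parity condition says that $\omega_Y\otimes L$ is a square.

It follows that the Igusa tower, which parametrizes bases of $H^n(X,\Z/p^r)$, is irreducible in the second case of \eqref{main} and has $2^h-1$ components in the first. Over large finite fields, \eqref{main} gives the distribution of the zeta functions of hypersurfaces modulo $p^r$, and that of the $p$-parts of the class groups of plane curves.

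The Picard--Lefschetz argument does not apply, because $H^n(X,\Z_p)$ is ramified along the Hasse--Witt divisor and not along the discriminant. We avoid studying that divisor. Instead we describe the dual of $H^n(X,\Z/p^r)$ by an equation in Witt vectors, and extend this equation to a normal affine toric variety $B$. At the torus-fixed point of $B$ its solutions are just the functions $\varphi$ on the lattice points of the Newton polytope which vanish on the boundary. Any three consecutive lattice points $u-e,u,u+e$, with $u$ interior, define a curve in $B$ through the fixed point. The monodromy along this curve changes a single value of $\varphi$:
\begin{equation}\label{refl}
\varphi(u)\longmapsto \varphi(u+e)+\varphi(u-e)-\varphi(u).
\end{equation}
These reflections have integer entries and do not depend on $p$. We show that they generate either $\GL_h(\Z)$ or the stabilizer of a vector modulo $2$. Only the determinant then remains, and it is controlled by a family of plane cubics inside $B$.

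Our result concerns the part of slope zero of crystalline cohomology. We make no claim about the pieces of intermediate slope, or about complete intersections.

Igusa's theorem was extended to principally polarized abelian varieties by Faltings and Chai (\cite{FC90} V.7) and by Ekedahl, who also treated the moduli space of curves \cite{Ek91}. Achter and Pries extended it to the $p$-rank strata of that space \cite{AP08}. See \cite{Ch08} for a survey of the available methods. Ekedahl's theorem contains the case of plane quartics, but it says nothing about plane curves of higher degree. D'Addezio's proof of the parabolicity conjecture \cite{DA23} gives access to the Zariski closure of $G$, which does not determine $G$. To our knowledge the problem was open in general, even for plane curves.

Several ingredients of the proof have precedents. The matrices of section 3 are those of Stienstra \cite{St87} and Vlasenko \cite{Vl18}. Adolphson and Sperber \cite{AS16} rescaled the Hasse--Witt matrix and used convexity to prove its generic invertibility, and our variety $B$ builds on that idea. Obtaining a group of integer matrices from a totally degenerate boundary is in the spirit of \cite{FC90}. Finally, for plane curves of odd degree in characteristic $2$, the invariant modulo $2$ was discovered by Cais, Ellenberg and Zureick-Brown \cite{CEZ13}, as a rational $2$-torsion point of the Jacobian.

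The paper is arranged as follows. Section 2 fixes the notation. In section 3 we obtain the equation for the $p$-adic cohomology. In section 4 we construct $B$ and find the reflections \eqref{refl}, the determinant and the invariant modulo $2$. In section 5 we compute the group generated by the reflections, and deduce \eqref{main} and its consequences.

\section{Notation and setting}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. We write $W_r$ for Witt vectors of length $r$, $\sigma$ for their Frobenius endomorphism, and $[a]$ for the Teichm\"uller lift. Cohomology with coefficients in $\Z/p^r$ or $\Z_p$ is \'etale cohomology. The constant term of a Laurent polynomial is denoted by $\ct$.

Let $Y$ be a smooth projective toric variety of dimension $m=n+1\geq2$, and let $L$ be an ample line bundle with polytope $\Delta\subset\R^m$. We consider two cases:
\begin{itemize}
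\item[(P)] $Y=\PP^m$ and $L=\O(d)$, with $d\geq m+1$;
\item[(T)] $L=L_0^{\otimes d}$ with $L_0$ ample, and $d$ is sufficiently large in terms of the polytope of $L_0$.
\end{itemize}
The bound on $d$ in (T) will not depend on $p$. We choose coordinates in which the origin is a vertex of $\Delta$ and the edges at the origin point along the standard basis $e_1,\dots,e_m$. In case (P) we have $\Delta=\{y: y_i\geq0,\ \sum y_i\leq d\}$.

Let $A=\Delta\cap\Z^m$, let $J\subset A$ be the set of interior lattice points, and put $h=|J|$. The point
\[
o=(1,\dots,1)
\]
belongs to $J$. A function on $J$ is always extended by zero to $A$. We write $\delta_u$ for the characteristic function of $u\in J$.

A section of $L$ is a polynomial $f=\sum_{a\in A}c_ax^a$, and $X_f\subset Y$ is its divisor. Taking the $c_a$ to be indeterminates, we get the generic hypersurface over the field $k(c)$. Let $X$ be its base change to an algebraic closure. The \emph{monodromy group} $G$ is the image of the absolute Galois group of $k(c)$ in $\mathrm{Aut}\,H^n(X,\Z_p)$.

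Let $\Theta\subset A$ be the set of points all of whose coordinates are odd. Each facet of $\Delta$ is given by an inequality $\ell\geq0$, where $\ell$ is an integral affine function with primitive linear part. If $D_\ell$ is the corresponding divisor, then
\[
\omega_Y\otimes L\cong\O\Big(\sum_\ell(\ell(o)-1)D_\ell\Big).
\]
The facets through the origin have coefficient zero, and the other $D_\ell$ form a basis of $\mathrm{Pic}\,Y$. So $\omega_Y\otimes L$ is a square if and only if every $\ell$ is odd on $o+2\Z^m$. When this holds, $\Theta\subset J$. We define $\theta\in\Z^J$ by
\[
\theta=\begin{cases}\text{the characteristic function of }\Theta&\text{if $\omega_Y\otimes L$ is a square},\\0&\text{otherwise}.\end{cases}
\]
In case (P), $\theta\neq0$ if and only if $d-m$ is odd, that is, $d-n$ is even.

\section{Unit-root cohomology}

For $s\geq0$ we define a matrix $M_s=M_s(f)$, with rows and columns indexed by $J$, by
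\begin{equation}\label{matrix}
M_s(u,v)=\ct\left(\frac{c_vx^v\,f^{\,p^s-1}}{(c_ux^u)^{p^s}}\right)
=\sum_{v+a_1+\dots+a_{p^s-1}=p^su}\frac{c_v\,c_{a_1}\cdots c_{a_{p^s-1}}}{c_u^{p^s}},
\end{equation}
where the $a_j$ run over $A$. The entries are Laurent polynomials in the $c_a$ with integer coefficients, and $M_0=1$. To regard $M_s$ as a matrix of Witt vectors, we replace each monomial in the $c_a$ by its Teichm\"uller lift.

Let $K$ be an algebraically closed field of characteristic $p$. Let $f$ have coefficients in $K$, with $c_u\neq0$ for all $u\in J$, and let $I\cong L^{-1}$ be the ideal sheaf of $X_f$. We recall (\cite{Da78} \S7) that
\[
H^j(Y,\O)=0\quad(j>0),\qquad H^j(Y,I)=0\quad(j\neq m),
\]
and that the forms $x^uf^{-1}\,d\log x_1\wedge\dots\wedge d\log x_m$, $u\in J$, are a basis of $H^0(Y,\omega_Y(X_f))$.

Let $\mathbb T\subset\mathbb A^m\subset Y$ be the torus and the chart corresponding to the origin of $\Delta$. For any abelian sheaf $\mathcal F$ on $Y$, the standard covering of $\mathbb A^m\setminus\{0\}$ gives a functorial map
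\[
\cl:\Gamma(\mathbb T,\mathcal F)\to H^{m-1}(\mathbb A^m\setminus\{0\},\mathcal F)\to H^m_{\{0\}}(Y,\mathcal F)\to H^m(Y,\mathcal F).
\]
On the image of $\cl$, Serre duality is computed by the residue at $0$. Hence the classes $\cl(fx^{-v})$ for $v\in J$ form a basis of $H^m(Y,I)$, and $\cl(fx^{-v})=0$ for all other $v\in\Z^m$. The same holds over $W_r(K)$ for the ideal sheaf $\tilde I$ of the lift $\tilde f=\sum[c_a]x^a$. Expanding $\tilde f^{\,p^s-1}$, we obtain
\begin{equation}\label{power}
\cl\left(\Big(\frac{\tilde f}{[c_u]x^u}\Big)^{p^s}\right)=\sum_{v\in J}M_s(u,v)\,\cl\left(\frac{\tilde f}{[c_v]x^v}\right).
\end{equation}
Modulo $p$, this says that $M_s$ is the matrix of the $s$-th power of Frobenius on $H^m(Y,I)\cong H^n(X_f,\O)$. Thus $M_1$ is the Hasse--Witt matrix, and
\begin{equation}\label{dets}
\det M_s=(\det M_1)^{1+p+\dots+p^{s-1}}\quad\text{in }K.
\end{equation}

\begin{prp}\label{equation}
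Suppose that $\det M_1\neq0$ in $K$. Then $H^n(X_f,\Z_p)$ is free of rank $h$, and its reduction modulo $p^r$ is $H^n(X_f,\Z/p^r)$. The dual of the latter is isomorphic to the module of column vectors $b\in W_r(K)^J$ such that
\begin{equation}\label{eq}
M_r\,b=\sigma(M_{r-1}\,b).
\end{equation}
The isomorphism commutes with all automorphisms of $K$ which fix the coefficients of $f$.
\end{prp}

\begin{proof}
Let $W_rI$ be the kernel of $W_r\O_Y\to W_r\O_{X_f}$. Since $H^j(Y,W_r\O)=0$ for $j>0$, we have
\[
H:=H^m(Y,W_rI)\cong H^n(X_f,W_r\O).
\]
Write $F$ and $V$ for Frobenius and Verschiebung on $H$. For a $\sigma$-linear endomorphism $F$ of a $W(K)$-module of finite length, $F-1$ is surjective. So the Artin--Schreier--Witt sequence identifies $H^n(X_f,\Z/p^r)$ with $H^{F=1}$.

The sheaf $I$ has cohomology only in degree $m$. Therefore $H$ has a filtration, stable under $F$, with $r$ graded pieces equal to $H^m(Y,I)$ up to Frobenius twist, and $H/VH=H^m(Y,I)$. In particular $H$ has length $rh$, and $F$ is bijective on $H$. It follows that $VH=VFH=pH$. By Nakayama's lemma and a comparison of lengths, $H$ is free over $W_r(K)$ with basis
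\[
\eta_u=\cl\big([f/(c_ux^u)]\big),\qquad u\in J.
\]

Let $\tilde Y$ be the toric lift of $Y$ to $W_r(K)$, and consider the ghost map
\[
w:W_r\O_Y\to\O_{\tilde Y},\qquad (a_0,\dots,a_{r-1})\mapsto\sum_jp^j\,\tilde a_j^{\,p^{r-1-j}}.
\]
It is a ring homomorphism, independent of the lifts $\tilde a_j$. It restricts to $\sigma^{r-1}$ on $W_r(K)$, and it sends $W_rI$ into $\tilde I$. So it induces a $\sigma^{r-1}$-linear map $w:H\to H^m(\tilde Y,\tilde I)$. By \eqref{power}, the coordinates of $w(\eta_u)$ and $w(F\eta_u)$ are the $u$-th rows of $M_{r-1}$ and $M_r$ respectively. By \eqref{dets}, $w$ is bijective. Hence $\sum y_u\eta_u$ is fixed by $F$ if and only if the row vector $z=\sigma^{r-1}(y)$ satisfies
\begin{equation}\label{roweq}
\sigma(z)M_r=zM_{r-1}.
\end{equation}

By Lang's theorem, $M_rM_{r-1}^{-1}=\sigma(g)g^{-1}$ for some $g\in\GL_h(W_r(K))$. Now \eqref{roweq} says that $zg$ has entries in $\Z/p^r$, and \eqref{eq} says that $g^{-1}M_{r-1}b$ has entries in $\Z/p^r$. So both modules of solutions are free of rank $h$, and $(z,b)\mapsto zM_{r-1}b$ is a perfect pairing between them. The identification and the pairing commute with automorphisms of $K$ fixing the $c_a$.

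Finally, the transition maps between the modules $H$ for different $r$ are surjective, and $F-1$ is surjective on their kernels. So the transition maps between the $H^n(X_f,\Z/p^r)$ are surjective, which gives the first assertion.
\end{proof}

\section{Building up the monodromy}

For $u\in J$, consider the cone of relations which express $u$ as a barycentre of other points:
\[
C_u=\Big\{l\in\R^A:\ l_a\geq0\text{ for }a\neq u,\quad\sum_al_a=0,\quad\sum_al_a\,a=0\Big\}.
\]
The sum $C=\sum_{u\in J}C_u$ is a rational polyhedral cone. Put
\[
Q=C\cap\Z^A,\qquad B=\Spec k[Q],
\]
where $l\in Q$ corresponds to the monomial $c^l=\prod c_a^{l_a}$. Then $B$ is a normal irreducible variety. The group generated by $Q$ is the intersection of $\Z^A$ with the span of $C$, so it is a direct summand of $\Z^A$. Hence $k(c)$ is purely transcendental over the function field $k(B)$.

By \eqref{matrix}, every monomial in the $u$-th row of $M_s$ has its exponent in $C_u$. The entries of $M_s$ therefore lie in $\Z[Q]$, and they define sections of $W_r\O_B$.

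\begin{lmm}\label{face}
Let $P\subset\Delta$ be a lattice polytope of any dimension, and put $f_P=\sum_{a\in P\cap A}c_ax^a$. Then $C_P=\sum_{u\in J\cap P}(C_u\cap\R^{P\cap A})$ is a face of $C$. Let
\[
B_P=\Spec k[C_P\cap\Z^A]\subset B
\]
be the closed irreducible subvariety on which the monomials outside this face vanish. On $B_P$, the $u$-th row of $M_s$ is the $u$-th row of $M_s(f_P)$ if $u\in P$. It is the $u$-th row of the identity matrix if $u\notin P$ or if $u$ is a vertex of $P$.
\end{lmm}

\begin{proof}
Let $\alpha(y)$ be the Euclidean distance from $y$ to $P$. Let $\beta(y)=\kappa-|y|^2$, with $\kappa$ so large that $\beta>0$ on $\Delta$. Put $\psi=\alpha^2/\beta$.

A nonzero $l\in C_u$ expresses $u$ as a weighted average of points $a\neq u$. Denote averages with these weights by a bar. The function $\alpha$ is convex, $\beta$ is strictly concave, and $(\alpha,\beta)\mapsto\alpha^2/\beta$ is convex for $\beta>0$. Hence
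\[
\psi(u)\ \leq\ \bar\alpha^2/\beta(u)\ \leq\ \bar\alpha^2/\bar\beta\ \leq\ \bar\psi,
\]
and the middle inequality is strict unless $\bar\alpha=0$. Thus $\sum_al_a\psi(a)\geq0$ on $C_u$, with equality exactly when $l$ is supported on $P$. This linear form cuts out $C_P$, which is therefore a face.

In the $u$-th row of \eqref{matrix}, the monomials which survive on $B_P$ are those whose exponent is supported on $P$. If $u\in P$, they make up the $u$-th row of $M_s(f_P)$. If $u\notin P$, or if $u$ is a vertex of $P$, the only surviving term has $v=a_1=\dots=u$.
\end{proof}

When $P$ is a point, $B_P$ is a point $O$, at which all nonconstant monomials vanish. It lies on every $B_P$, and every $M_s$ is the identity at $O$. In particular, the open set $B^\circ\subset B$ on which $\det M_1\neq0$ contains $O$, and Proposition \ref{equation} applies to the generic hypersurface.

Let $\mathcal E_r$ be the \'etale sheaf on $B^\circ$ of solutions $b\in(W_r\O)^J$ of \eqref{eq}. All the $M_s$ are invertible on $B^\circ$, by \eqref{dets} at the generic point. The Lang map of $\GL_h(W_r)$ is finite, \'etale and surjective, so \'etale locally we may write $M_rM_{r-1}^{-1}=\sigma(g)g^{-1}$. It follows that $\mathcal E_r$ is a locally constant sheaf of free $\Z/p^r$-modules of rank $h$, and that its formation commutes with base change. Its fibre at $O$ is $(\Z/p^r)^J$. We put
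\[
\Pi_r=\mathrm{Im}\Big(\pi_1(B^\circ,O)\to\GL\big((\Z/p^r)^J\big)\Big).
\]

\begin{prp}\label{compare}
There is an isomorphism from the dual of $H^n(X,\Z/p^r)$ to $(\Z/p^r)^J$ which identifies the image of $G$ with $\Pi_r$.
\end{prp}

\begin{proof}
By Proposition \ref{equation}, this dual is the fibre of $\mathcal E_r$ at an algebraic closure of $k(c)$, with its Galois action. The Galois group of $k(c)$ surjects onto that of $k(B)$, because the extension is purely transcendental. The latter group surjects onto $\pi_1(B^\circ)$, because $B^\circ$ is normal and irreducible.
\end{proof}

\stars

We now produce elements of $\Pi_r$. Let $u\in J$, and let $e\in\Z^m$ be a primitive vector with $u\pm e\in A$. For a function $\varphi$ on $J$, put
\[
D_{u,e}(\varphi)=\varphi(u+e)+\varphi(u-e)-2\varphi(u),\qquad s_{u,e}(\varphi)=\varphi+D_{u,e}(\varphi)\,\delta_u.
\]
Then $s_{u,e}\in\GL(\Z^J)$ is the reflection \eqref{refl}.

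\begin{prp}\label{reflection}
The reduction of $s_{u,e}$ modulo $p^r$ belongs to $\Pi_r$.
\end{prp}

\begin{proof}
Let $P$ be the segment from $u-e$ to $u+e$. Then $B_P$ is the affine line with coordinate $t=c_{u+e}c_{u-e}/c_u^2$. On it, the rows of \eqref{eq} indexed by $v\neq u$ read $b_v=\sigma(b_v)$. For the remaining row we have
\begin{equation}\label{row}
(M_sb)_u=\ct\Big(g^{p^s-1}\big(b_{u-e}\,\gamma_-z^{-1}+b_u+b_{u+e}\,\gamma_+z\big)\Big),\qquad g=\gamma_-z^{-1}+1+\gamma_+z.
\end{equation}
Here $z$ is a variable, and $\gamma_\pm$ are any elements with $\gamma_+\gamma_-=[t]$, since the constant term depends only on their product.

Let $K$ be algebraically closed and let $t\in K$. Suppose that $\rho\in W_r(K)$ satisfies $\rho(1-\rho)=[t]$. We claim that the triples
\begin{equation}\label{triples}
(b_{u-e},b_u,b_{u+e})=(1,1,1),\qquad(0,1-\rho,1),\qquad(0,\rho,1)
\end{equation}
satisfy $(M_rb)_u=\sigma((M_{r-1}b)_u)$, where both sides are computed by \eqref{row}.

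By the symmetry $\rho\leftrightarrow1-\rho$ it is enough to treat the first two. Take $\gamma_+=\rho$ and $\gamma_-=1-\rho$, so that $g=(1+z)(\rho+(1-\rho)z^{-1})$. For these two triples, \eqref{row} equals
\[
\ct\big(g^{p^s}\big)\qquad\text{and}\qquad\ct\Big(g^{p^s}\frac z{1+z}\Big).
\]
Write $\sigma(g)^{p^{r-1}}=\sum_jg_jz^j$, where $\sigma$ acts on the coefficients. Since $g(z)^p\equiv\sigma(g)(z^p)$ modulo $p$, we have $g^{p^r}=\sum_jg_jz^{pj}$ over $W_r(K)$. This proves the claim for the first triple. For the second, we expand $z/(1+z)$ in powers of $z$, and the claim becomes
\[
\sum_{j\geq1}(-1)^{pj-1}g_{-j}=\sum_{j\geq1}(-1)^{j-1}g_{-j}.
\]
This is clear if $p$ is odd. If $p=2$, differentiating the power $\sigma(g)^{2^{r-1}}$ shows that $jg_j$ is divisible by $2^{r-1}$. Hence $2g_j=0$ for odd $j$, and the equality holds again. This proves the claim.

Now consider the connected curve $Z=\Spec k[\xi,(1-2\xi)^{-1}]$, mapping to $B_P$ by $t=\xi(1-\xi)$. Applying the claim with $r=1$ to the difference of the last two triples, we find $M_1(u,u)=(1-2\xi)^{p-1}$. So $Z$ maps into $B^\circ$. By Hensel's lemma there is a unique lift $\rho\in W_r(\O(Z))$ of $\xi$ with $\rho(1-\rho)=[t]$.

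For $\varphi\in(\Z/p^r)^J$, put
\[
b=(1-\rho)\,\varphi+\rho\,s_{u,e}(\varphi).
\]
Then $b_v=\varphi(v)$ for $v\neq u$. The triple of values of $\varphi$ at $u-e,u,u+e$ is a $\Z/p^r$-linear combination of $(1,1,1)$, $(0,1,1)$ and $(0,0,1)$. The triple of values of $b$ is the same combination of the triples \eqref{triples}. So $b$ satisfies \eqref{eq} at every geometric point of the reduced scheme $Z$, and it is a section of $\mathcal E_r$ over $Z$.

The points $\xi=0$ and $\xi=1$ both map to $O$. The values of $b$ at these points are $\varphi$ and $s_{u,e}(\varphi)$. An \'etale path in $Z$ from $0$ to $1$ therefore gives a loop at $O$ which acts by $s_{u,e}$.
\end{proof}

\stars

The reflections have determinant $-1$. The other determinants come from Igusa's theorem, which we use in the following form (\cite{Ig68}; \cite{Ka73} 4.3; \cite{KM85} 12.6). Let $E$ be the universal deformation over $k[[t]]$ of a supersingular elliptic curve. Then the Galois group of $k((t))$ acts on the $p$-adic Tate module of the generic fibre of $E$ through a character with image $\Z_p^\times$.

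\begin{prp}\label{determinant}
The map $\det:\Pi_r\to(\Z/p^r)^\times$ is surjective.
\end{prp}

\begin{proof}
Let $P\subset\Delta$ be the pentagon in the plane $y_3=\dots=y_m=1$ whose vertices have first two coordinates
\[
(0,0),\quad(2,0),\quad(2,1),\quad(1,2),\quad(0,2).
\]
Every point of $P\cap J$ other than $o$ is a vertex of $P$. By Lemma \ref{face}, all rows of $M_s$ except the row $o$ are rows of the identity on $B_P$. So on $B_P\cap B^\circ$ the coordinates $b_v$, $v\neq o$, map $\mathcal E_r$ onto a constant sheaf of rank $h-1$. The kernel, which is isomorphic to $\det\mathcal E_r$, is defined by
\[
M_r(o,o)\,b_o=\sigma\big(M_{r-1}(o,o)\,b_o\big).
\]
This is equation \eqref{eq} for the plane cubic $f_P/(x_3\cdots x_m)$. That curve is the generic cubic without the monomials $x_1^3$ and $x_2^3$, that is, the generic cubic through two given points. By Proposition \ref{equation}, it suffices to show that the Galois character of its $H^1$ with coefficients in $\Z/p^r$ is surjective.

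This character factors through the fundamental group of the space of smooth ordinary cubics through the two points, and it has the same image as that group. Embed the curve $E$ of Igusa's theorem in $\PP^2_{k[[t]]}$. Choose two sections with distinct reductions, and move them to the two given points by a projective transformation. We obtain a $k((t))$-point of our space at which the character is already surjective.
\end{proof}

In characteristic $2$ there is also an upper bound.

\begin{prp}\label{invariant}
If $p=2$, then $\theta$ modulo $2$ is a global section of $\mathcal E_1$. Hence $\Pi_r$ fixes $\theta$ modulo $2$.
\end{prp}

\begin{proof}
We may assume that $\theta\neq0$, so that $\Theta\subset J$. For $u\in J$,
\[
(M_1\theta)_u=c_u^{-2}\sum_{v\in\Theta,\ 2u-v\in A}c_v\,c_{2u-v}.
\]
The map $v\mapsto2u-v$ preserves parities, so it is an involution of the range of summation. The terms cancel in pairs, except for the term $v=u$ when $u\in\Theta$. Thus $M_1\theta=\theta=\sigma(\theta)$.

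For the last assertion, recall from \eqref{power} that $M_s$ is the matrix of the $s$-th power of Frobenius modulo $p$. Hence $M_r\equiv\sigma(M_{r-1})M_1$ modulo $p$, and \eqref{eq} reduces to $M_1b=\sigma(b)$. So reduction defines a map $\mathcal E_r\to\mathcal E_1$, which at $O$ is reduction modulo $p$.
\end{proof}

\section{Maximality of the monodromy}

Let $\Gamma\subset\GL(\Z^J)$ be the group generated by all the reflections $s_{u,e}$. We will determine $\Gamma$ by a computation near the corner of $\Delta$ at the origin. In case (P) this computation covers the whole polytope. In case (T) we need a lemma to propagate it.

Put $J'=J\setminus\{o\}$. Call a subset $S\subset J'$ \emph{saturated} if, for all $w$ and all primitive $e$,
\[
w-e\in S,\quad w\in S,\quad w+e\in J',\quad w+2e\in A\qquad\Longrightarrow\qquad w+e\in S.
\]

\begin{lmm}\label{saturated}
In case {\rm(T)} there is a constant $R$, independent of $d$, with the following property for large $d$. A saturated set which contains all points of $J'$ within distance $R$ of the origin is equal to $J'$.
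\end{lmm}

\begin{proof}
A \emph{box} is a product of intervals of at least two integers, with respect to some basis of $\Z^m$. It is a \emph{cube} if every interval has exactly two elements. Call a box \emph{good} if it lies in $J'$, and still lies in $A$ after each interval is lengthened by one at both ends. If a saturated set $S$ contains a cube of a good box, then it contains the box, as one sees by extending in one direction at a time.

Call a real point of $\Delta$ \emph{deep} if its distance from the boundary is at least $3\sqrt m+2$. The deep points form a convex set. For large $d$ it contains a lattice point at bounded distance from the origin. Join this point by a segment to any other deep lattice point, and round the points of the segment to lattice points $y$. The boxes $y+\{-1,0,1\}^m$ are good, and consecutive ones share a cube. If $R$ is large, the first box lies in $S$. Hence $S$ contains all deep lattice points.

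Now let $w\in J'$. For large $d$, the facets within any fixed distance of $w$ pass through a common vertex. Let $b_1,\dots,b_m$ be the basis given by the edges at this vertex. There is an integer $\nu$, depending only on $Y$, such that for large $d$ the box $\{w+\sum n_ib_i:0\leq n_i\leq\nu\}$ lies in $J$, its enlargement lies in $A$, and its cube opposite to $w$ is deep. If this box contains $o$, then $w$ is at bounded distance from the origin, and $w\in S$ by the choice of $R$. Otherwise the box is good, and again $w\in S$.
\end{proof}

\begin{prp}\label{group}
We have $\Gamma=\{g\in\GL(\Z^J):g\theta\equiv\theta\bmod2\}$.
\end{prp}

\begin{proof}
We have $\theta(u+e)=\theta(u-e)$ whenever $u\pm e\in A$, so $\Gamma$ fixes $\theta$ modulo $2$. The points $o\pm(e_1-e_2)$ lie on the boundary, so $s_{o,e_1-e_2}$ just changes the sign of $\varphi(o)$. This settles case (P) with $d=m+1$, where $h=1$. From now on we assume $d\geq m+2$ in case (P), so that $o+e_i\in J$ for all $i$.

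Let $N$ be the group of linear forms $\lambda:\Z^J\to\Z$ such that $\lambda(\delta_o)=0$ and the transvection
\[
\tau_\lambda:\varphi\mapsto\varphi+\lambda(\varphi)\delta_o
\]
belongs to $\Gamma$. The product $s_{o,e_i}\,s_{o,e_1-e_2}$ shows that the form $\varphi\mapsto\varphi(o+e_i)$ is in $N$. Call a pair $(w,e)$ \emph{admissible} if $w\in J'$, $e$ is primitive and $w\pm e\in A\setminus\{o\}$.

\medskip

\emph{Step 1: $D_{w,e}\in N$ for every admissible pair.}
Call $w\in J'$ \emph{active} if $\lambda(\delta_w)=1$ for some $\lambda\in N$. If $(w,e)$ is admissible, then $s_{w,e}$ fixes $\delta_o$. Conjugation by $s_{w,e}$ therefore takes $\tau_\lambda$ to $\tau_{\lambda'}$, where
\[
\lambda'=\lambda\circ s_{w,e}=\lambda+\lambda(\delta_w)D_{w,e}.
\]
So if $w$ is active, then $D_{w,e}\in N$, and consequently $w\pm e$ are active if they lie in $J$. It remains to show that every point of $J'$ is active.

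Consider case (P). The points $o+e_i$ are active. If $o+2e_i\in J$, choose $j\neq i$. We reach $o+e_i+e_j$ from $o+e_i$ in the direction $e_j$, and then $o+2e_i$ in the direction $e_i-e_j$. Continuing in the direction $e_i$, we reach all points of $J'$ of the form $o+\nu e_i$. Any $y\in J'$ has a coordinate $y_i\geq2$. It is reached from $o+(y_i-1)e_i$ by increasing the other coordinates, along lines which avoid $o$.

In case (T) the same argument applies within any fixed distance of the origin. The set of active points is saturated, so Lemma \ref{saturated} concludes.

\medskip

\emph{Step 2: $N$ contains every $\lambda$ with $\lambda(\delta_o)=0$ and $\lambda(\theta)$ even.}
Let $\chi:J'\to\Q/\Z$ be a function annihilated by $N$, extended by zero to the boundary points. By duality, it suffices to show that $\chi=\epsilon\theta$ on $J'$, for some $\epsilon\in\Q/\Z$ with $2\epsilon=0$. We know that $\chi(o+e_i)=0$, and that $D_{w,e}(\chi)=0$ for all admissible pairs.

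Consider case (P), and put $\epsilon_i=\chi(o+2e_i)$. The vanishing of second differences gives $\chi(o+\nu e_i)=(\nu-1)\epsilon_i$ for $\nu\geq1$, as long as the point lies in $A$. Let $y\in A$ have positive coordinates, with $y_i\geq2$. For $j\neq i$, the values of $\chi$ on the line through $y$ in the direction $e_j$ form an arithmetic progression, which starts with $0$ on the facet $y_j=0$. Hence
\begin{equation}\label{chi}
\chi(y)=(y_i-2)\Big(\prod_{j\neq i}y_j\Big)\,\epsilon_i.
\end{equation}

If $d=m+2$, the points $o+2e_i$ lie on the boundary, and all the $\epsilon_i$ vanish. Otherwise $o+2e_i+e_j\in A$ for $j\neq i$. Computing $\chi$ at this point from \eqref{chi}, once with $i$ and once with $j$, gives $2\epsilon_i=0$. Since $\chi(o+e_i+e_j)=0$, the admissible pair $(o+e_i+e_j,\,e_i-e_j)$ gives $\epsilon_i+\epsilon_j=0$. So in either case all the $\epsilon_i$ equal one element $\epsilon$ with $2\epsilon=0$. By \eqref{chi}, $\chi=\epsilon\mathbf 1_\Theta$ on $A\setminus\{o\}$. If $\theta=0$, the boundary point $(d-m+1,1,\dots,1)$ belongs to $\Theta$, and so $\epsilon=0$.

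In case (T) the same computation gives an $\epsilon$ with $2\epsilon=0$ such that $\chi'=\chi-\epsilon\mathbf 1_\Theta$ vanishes within any fixed distance of the origin. We have $D_{w,e}(\chi')=0$ for all admissible pairs, so the zero set of $\chi'$ in $J'$ is saturated. By Lemma \ref{saturated}, $\chi'=0$ on $J'$. Suppose that $\theta=0$. Then some facet function $\ell$ is even on $o+2\Z^m$. For large $d$, its facet contains a point $y\in\Theta$ far from all the other facets. Choose a vector $e$, independent of $d$, with $\ell(y+e)=1$. The pair $(y+e,e)$ is admissible and $y+2e\in J'$, so $\chi'(y)=0$. Since $\chi(y)=0$, we get $\epsilon=0$.

\medskip

\emph{Step 3: all the $\delta_w$ lie in the orbit $\Gamma\delta_o$.}
For $a\in\Z^J$, let $U_a$ be the group of maps $\varphi\mapsto\varphi+\lambda(\varphi)a$ with $\lambda(a)=0$ and $\lambda(\theta)$ even. We have $gU_ag^{-1}=U_{ga}$ for $g\in\Gamma$. By Step 2, $U_a\subset\Gamma$ for every $a\in\Gamma\delta_o$.

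Suppose that $\delta_v\in\Gamma\delta_o$, that $w=v+e\in J$ with $e$ primitive, and that $w+e\in A$. Then $s_{w,e}(\delta_v)=\delta_v+\delta_w$. If $\theta\neq0$, its support contains the three points $o$, $o+2e_1$ and $o+2e_2$. So in all cases there is a form $\lambda$ with $\lambda(\delta_v)=0$, $\lambda(\delta_w)=-1$ and $\lambda(\theta)$ even. The corresponding element of $U_{\delta_v}$ sends $\delta_v+\delta_w$ to $\delta_w$. Hence $\delta_w\in\Gamma\delta_o$.

In case (P) every point of $J$ is reached from $o$ by such steps in the directions $e_i$. In case (T) this holds near the origin, and the set of $w\in J'$ with $\delta_w\in\Gamma\delta_o$ is saturated. We apply Lemma \ref{saturated} once more.

\medskip

\emph{Step 4: conclusion.}
We now know that $U_{\delta_w}\subset\Gamma$ for all $w\in J$. If $\theta=0$, then $\Gamma$ contains all elementary matrices and a reflection, so $\Gamma=\GL(\Z^J)$.

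Suppose that $\theta\neq0$. Use the basis $\varepsilon_o=\theta$, $\varepsilon_w=\delta_w$ for $w\in J'$, with dual basis $\varepsilon_w^*$. For $v\neq w$ put $E_{vw}=1+\varepsilon_v\otimes\varepsilon_w^*$. For $v,w\in J'$, both $E_{vw}$ and $E_{vo}^2$ belong to $U_{\delta_v}$. For $w=o+e_1$, which is not in $\Theta$, the map $1+\delta_o\otimes\varepsilon_w^*$ belongs to $U_{\delta_o}$. Its product with the $E_{vw}$ for $v\in\Theta\setminus\{o\}$ is $E_{ow}$. Taking commutators, we get $E_{ow}\in\Gamma$ for all $w\in J'$.

Let $g\in\GL(\Z^J)$ fix $\theta$ modulo $2$. After multiplying by a reflection, we may assume that $\det g=1$. The vector $g\theta$ is primitive. Its coordinate at $\varepsilon_o$ is odd, and its other coordinates are even. Using the $E_{vw}$ with $v,w\in J'$, we bring it to the form $a\varepsilon_o+b\varepsilon_w$, with $a$ odd and $b$ even. The operations $a\mapsto a\pm b$ and $b\mapsto b\pm2a$ are available, and one of them decreases $|a|+|b|$ as long as $b\neq0$. We arrive at $(a,b)=(\pm1,0)$. The sign can be changed by the sequence $(-1,0)$, $(-1,2)$, $(1,2)$, $(1,0)$.

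So we may assume that $g\theta=\theta$. Then $g$ lies in the group generated by the $E_{ow}$ and $E_{vw}$ with $v,w\in J'$, and hence in $\Gamma$.
\end{proof}

We can now prove \eqref{main}, together with its toric version.

\begin{thr}\label{theorem}
In cases {\rm(P)} and {\rm(T)}, $H^n(X,\Z_p)$ is free of rank $h$. If $p=2$ and $\omega_Y\otimes L$ is a square, then $G$ is the stabilizer in $\GL(H^n(X,\Z_2))$ of a nonzero linear form on $H^n(X,\Z/2)$. Otherwise $G=\GL(H^n(X,\Z_p))$.
\end{thr}

\begin{proof}
Freeness follows from Proposition \ref{equation}. By Proposition \ref{reflection}, $\Pi_r$ contains the image of $\Gamma$ modulo $p^r$.

Suppose that $p$ is odd or that $\theta=0$. By Proposition \ref{group}, $\Gamma$ contains the squares of all elementary matrices, and it contains these matrices themselves if $\theta=0$. So $\Pi_r$ contains $\SL_h(\Z/p^r)$. By Proposition \ref{determinant}, $\Pi_r=\GL_h(\Z/p^r)$.

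Suppose that $p=2$ and $\theta\neq0$. Since $\SL_h(\Z)$ surjects onto $\SL_h(\Z/2^r)$, Proposition \ref{group} shows that $\Pi_r$ contains every matrix of determinant $1$ which fixes $\theta$ modulo $2$. By Propositions \ref{determinant} and \ref{invariant}, $\Pi_r$ is the full stabilizer of $\theta$ modulo $2$.

By Proposition \ref{compare}, this determines the image of $G$ modulo $p^r$ for every $r$. Since $G$ is closed, the theorem follows.
\end{proof}

\stars

We end with the consequences over finite fields. Choose a basis of $H^n(X,\Z_p)$, and let $G_r$ be the image of $G$ in $\GL_h(\Z/p^r)$. Below, $q$ runs over the powers of $p$.

\begin{crl}\label{chebotarev}
Let $\Sigma\subset\GL_h(\Z/p^r)$ be stable under conjugation. Among the smooth members $X_f$ of $|L|$ defined over $\F_q$, consider those for which $H^n(X_{f,\overline{\F}_q},\Z/p^r)$ is free of rank $h$ and Frobenius acts on it by an element of $\Sigma$. Their proportion is
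\[
\frac{|\Sigma\cap G_r|}{|G_r|}+O(q^{-1/2}),
\]
where the implied constant depends on $Y$, $L$, $p$ and $r$.
\end{crl}

\begin{proof}
By constructibility and proper base change, these cohomology groups form a locally constant sheaf on a dense open subset of the parameter space over $\F_p$. Its geometric monodromy group is $G_r$. Its arithmetic monodromy group is the same. Indeed, either $G_r$ is the full linear group, or $p=2$ and the solution $\theta$ of Proposition \ref{invariant} is defined over $\F_2$. We conclude by the Chebotarev theorem (\cite{KS99} 9.7). The complement of the open subset contributes $O(q^{-1})$.
\end{proof}

For a smooth hypersurface in $\PP^{n+1}$ over $\F_q$, write the zeta function as
\[
P(t)^{(-1)^{n+1}}\Big/\prod_{i=0}^n(1-q^it).
\]
The reciprocal roots of $P$ which are $p$-adic units are the eigenvalues of geometric Frobenius on $p$-adic \'etale cohomology (\cite{Il79} II.5). If there are $h$ of them, all the others are divisible by $q$, because the Newton polygon lies on or above the Hodge polygon \cite{Ma73}. So Corollary \ref{chebotarev} says that, as $q\to\infty$, the polynomial $P(t)$ modulo $p^r$ is distributed like $\det(1-tg)$ for a uniformly random $g\in G_r$. Applying this to companion matrices gives the following.

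\begin{crl}
Let $d\geq n+2$, and let $P_0\in(\Z/p^r)[t]$ have degree $h$, constant term $1$ and invertible leading coefficient. If $p=2$ and $d-n$ is even, assume that $P_0(1)$ is even. Then for every sufficiently large power $q$ of $p$ there is a smooth hypersurface of degree $d$ in $\PP^{n+1}_{\F_q}$ with $P\equiv P_0\bmod p^r$.
\end{crl}

For a finite abelian $p$-group $H$, let $\mu_h(H)$ be the Haar probability that $g\in\GL_h(\Z_p)$ satisfies $\mathrm{Coker}(g-1)\cong H$.

\begin{crl}
Let $d\geq3$ and $h=\binom{d-1}2$. As $q\to\infty$, the proportion of smooth plane curves of degree $d$ over $\F_q$ whose degree zero class group has $p$-part isomorphic to $H$ tends to
\[
\big(|H[2]|-1\big)\,\mu_h(H)\quad\text{if $p=2$ and $d$ is odd},\qquad\mu_h(H)\quad\text{otherwise}.
\]
\end{crl}

\begin{proof}
The $p$-part of the class group is the cokernel of $\mathrm{Frob}-1$ on the $p$-adic Tate module of the Jacobian, which is dual to $H^1$. Whether this cokernel is isomorphic to $H$ can be read modulo $p^r$, for $r$ large in terms of $H$. So Corollary \ref{chebotarev} applies, and it gives the second case at once.

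The group $\GL_h(\Z_2)$ is transitive on nonzero vectors modulo $2$. So averaging a class function over the stabilizer of one such vector is the same as averaging it over $\GL_h(\Z_2)$, with each $g$ weighted by its number of nonzero fixed vectors modulo $2$. If $\mathrm{Coker}(g-1)\cong H$, this number is $|H[2]|-1$.
\end{proof}

\begin{rmk}
By \cite{FW89}, $\mu_h(H)$ tends to the Cohen--Lenstra probability $|\mathrm{Aut}\,H|^{-1}\prod_{i\geq1}(1-p^{-i})$ as $h\to\infty$. Thus, if $q$ tends to infinity before $d$, the $p$-parts of the class groups of plane curves follow the heuristic of \cite{CEZ13}, apart from the factor $|H[2]|-1$ for odd degrees in characteristic $2$. Our method says nothing about the limit $d\to\infty$ with $q$ fixed.
\end{rmk}

\end{document}
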